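\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\R}{\mathbb R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Two-term spectral asymptotics for elliptic systems\\ with arbitrary multiplicities}
\author{Claude}
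\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be an elliptic self-adjoint system on a closed manifold, with no assumption on the multiplicities of the eigenvalues of its principal symbol. We prove a two-term formula for the counting function of $A$, with an explicit second coefficient and an explicit oscillating term. The trajectories entering the formula branch only where eigenvalues have contact of infinite order, and the error is bounded by the measure of the closed trajectories through such points. In particular, the Duistermaat--Guillemin theorem extends to every elliptic system, and for real-analytic principal symbols the formula holds with no hypothesis on crossings or on dynamics. An example shows that the error term cannot be dropped.

\medskip
{\bf 2020 MSC classes:} primary 35P20; secondary 58J40, 58J50, 35J46, 81Q20.
\end{abstract}

\tableofcontents

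\section{Introduction}

The spectrum of an elliptic system is well understood when the system can be decoupled. If the principal symbol has simple eigenvalues, the spectrum splits into one series for each of them \cite{CV}. Capoferri \cite{C} realises these series as spectra of scalar operators by an almost-unitary diagonalization, which reduces spectral asymptotics to the scalar theory. Simplicity is a real restriction. Crossings of eigenvalues cannot in general be removed by a small perturbation, and they occur in crystal optics and anisotropic elasticity. At a crossing the eigenprojections and the Hamiltonian vector fields are typically discontinuous.

For a first order scalar operator in dimension $d$, Duistermaat and Guillemin \cite{DG} proved that the counting function satisfies
\begin{equation}\label{two}
N(\lambda)=\alpha\lambda^d+\beta\lambda^{d-1}+o(\lambda^{d-1})
\end{equation}
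if the periodic trajectories have measure zero. Gureev and Safarov removed this hypothesis by adding an oscillating term to $\beta$, see \cite{SV}. For systems with simple eigenvalues, $\beta$ was computed in \cite{CDV} and again in \cite{ASV}.

Less is known when multiplicities vary. Ivrii \cite{I1} obtained the remainder $O(\lambda^{d-1})$ for all systems, and \eqref{two} when almost all trajectories are nonperiodic and avoid the crossings. His general propagation theory \cite{I2,I3} uses generalised bicharacteristics, whose velocity at a crossing is only confined to a convex set. Rozenblum \cite{R}, and then Kamotski and Ruzhansky \cite{KR}, proved \eqref{two} for smoothly diagonalizable symbols. They impose conditions on the Poisson brackets of the eigenvalues, and require almost all \emph{broken} trajectories to be nonperiodic. Avetisyan, Fang and Vassiliev \cite[Sec.~10]{AFV} single out variable multiplicity as an unresolved issue, and record the expectation that trajectories must be allowed to branch where the multiplicity changes. We know of no formula with an oscillating term in this setting.

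In this paper we treat all smooth principal symbols at once. We show that branching matters only at contacts of infinite order, and we compute the contribution of all closed trajectories that avoid such contacts. No parametrix is constructed. We diagonalize the symbol only on a closed set, which is large enough to contain almost every trajectory through a crossing of finite order. We then write the semiclassical measure of the Schwartz kernel of the resolvent as a superposition of trajectories, and compare it with that of the adjoint.

Several tools are borrowed. The short-time trace formula is Ivrii's. Lemma~\ref{formal} follows Rellich's reduction \cite{Rel}. Matrix semiclassical measures are those of \cite{GMMP}, the decomposition into curves is Smirnov's \cite{Sm}, and almost everywhere flows were used for semiclassical limits in \cite{AFFGP}. Wave packets were propagated through codimension one crossings in \cite{H,FLR} and applied to trace formulae in \cite{CRR}. Our cut-off near crossing times comes from the adiabatic theorem without a gap, cf.\ \cite{AE}.

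\section{Statement of the problem}\label{problem}

Let $M$ be a closed connected manifold of dimension $d\ge2$. Points of $T'M:=T^*M\setminus\{0\}$ are denoted by $z=(x,\xi)$. Let $A$ be a classical elliptic self-adjoint pseudodifferential operator of order one on $m$-columns of half-densities. Its principal symbol $a$ is assumed to have a positive eigenvalue, and its subprincipal symbol is denoted by $a_0$. Let $\lambda_1\le\lambda_2\le\dots$ be the positive eigenvalues of $A$, with orthonormal eigenfunctions $v_k$, and let $N(\lambda):=\#\{k:\lambda_k<\lambda\}$.

As in \cite{C}, with summation over the coordinate index, we write
\[
\{B,C\}:=B_xC_\xi-B_\xi C_x,\qquad \{B,C,D\}:=B_xCD_\xi-B_\xi CD_x .
\]
We also put $H_Bf:=B_\xi f_x-B_xf_\xi$. Fix a cosphere bundle $S^*M$ and write $dx\,d\xi=r^{d-1}dr\,dS$. The \emph{energy surface} and its Liouville measure are
\[
\Sigma:=\{z:\ 1\in\operatorname{spec}a(z)\},\qquad
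\nu(O):=\int_{S^*M}\ \sum_{r>0:\ (x,r\xi)\in O}r^d\,dS\quad(O\subset\Sigma).
\]
For $z\in\Sigma$, let $\Pi(z)$ be the eigenprojection of $a(z)$ for the eigenvalue $1$, and $n(z)$ its rank.

The ordered eigenvalues of $a$ are locally Lipschitz. Hence at almost every point they are differentiable, and any two of them that agree have the same differential. By first order perturbation theory and homogeneity, at $\nu$-almost every $z\in\Sigma$ there is a vector $H(z)$ such that
\begin{equation}\label{velocity}
\Pi\,(H_af)\,\Pi=(Hf)\,\Pi\quad\text{for all smooth scalar }f.
\end{equation}
The field $H$ is bounded, and Euler's identity gives $(\xi\,dx)(H)=1$.

Denote by $e_1,\dots,e_m$ the eigenvalues of $a$, repeated according to multiplicity, and put
\[
D_k:=\sum_{|I|=k}\ \prod_{i,j\in I,\ i<j}(e_i-e_j)^2 .
\]
This is a polynomial in the entries of $a$. It is nonzero exactly where $a$ has at least $k$ distinct eigenvalues. We call a smooth function \emph{flat} on a set if it vanishes to infinite order at each point of that set.

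\begin{definition}
Let $k(z)$ be the largest $k$ such that $D_k$ does not vanish identically near $z$. The \emph{crossing set} $Z$ consists of the points $z$ at which $D_{k(z)}$ vanishes. The \emph{flat set} $\cF\subset Z$ consists of the points $z$ at which $D_{k(z)}$ is flat.
\end{definition}

Both sets are closed and conic. Outside $\cF$ the function $k(z)$ is locally constant. Outside $Z$ the multiplicities are locally constant, the eigenvalues and eigenprojections are smooth, and $H$ is the Hamiltonian vector field of the eigenvalue that equals $1$.

If $a$ is real-analytic, then $\cF=\emptyset$. The same is true on an open dense set of smooth symbols, namely those for which $D_m$ is nowhere flat. In general $\cF$ may have positive measure.

\begin{definition}
A \emph{characteristic} is a Lipschitz curve $z(t)$ in $\Sigma$ such that $H(z(t))$ is defined and $\dot z=H(z)$ for almost all $t$. It is a \emph{ray} if, on the open set of times at which $z(t)\notin\cF$, the projection $\Pi(z(t))$ agrees almost everywhere with a continuous function of $t$. A ray is \emph{closed} if it is periodic.
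\end{definition}

Thus a ray keeps its polarization at a crossing of finite order, and is free to change it on $\cF$. Since $\xi\cdot\dot x=1$ and $\xi(t)$ is Lipschitz, the periods of closed rays are bounded below by some $T_0>0$. Let $\cP$ be the union of the closed rays that avoid $\cF$, and $\cP_\cF$ the union of those that meet $\cF$. For the latter set, $\nu$ means outer measure.

\medskip
{\bf Question 1\ } Does \eqref{two} hold whenever the closed rays have measure zero?

\medskip
{\bf Question 2\ } What replaces \eqref{two} when they have positive measure?

\medskip
{\bf Question 3\ } What is $\beta$ when the eigenprojections cannot be differentiated?

\section{Main results}

We begin with the geometric fact needed to define the oscillating term.

\begin{proposition}\label{rays}
For $\nu$-almost every $z\in\Sigma\setminus Z$ there is exactly one ray starting at $z$, up to the first time it meets $\cF$. Before that time it meets $Z$ at a locally finite set of times. For almost every $z\in\cP$, the linearised return map of this ray over its minimal period $T(z)$ is the identity.
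\end{proposition}

Along such a ray, the eigenvalue $\mu$ that equals $1$ and its eigenprojection $\Pi$, together with all their derivatives, extend smoothly through the crossing times. Let $V(z)$ be the solution operator, over one period, of
\begin{equation}\label{transport}
\Pi\dot v=-i\,\Pi\Big(a_0-\frac i2\{\Pi,a-\mu,\Pi\}\Big)v,\qquad v(t)\in\operatorname{ran}\Pi(z(t)).
\end{equation}
The bracket is anti-Hermitian, so $V(z)$ is unitary. Let $c(z)$ be the Maslov factor of the ray, whose definition is recalled in subsection~\ref{packets}. Denote the eigenvalues of $\cM(z):=c(z)V(z)$ by $e^{iq_l(z)}$, $1\le l\le n(z)$. Define
\[
\alpha:=\frac1{d(2\pi)^d}\int_\Sigma n\,d\nu,\qquad
Q(\lambda):=\frac1{(2\pi)^d}\int_{\cP}\sum_{l}\frac{[\pi-q_l-\lambda T]_{2\pi}}{T}\,d\nu ,
\]
where $[\,\cdot\,]_{2\pi}\in[-\pi,\pi)$ is the residue modulo $2\pi$.

\begin{theorem}\label{main}
For every $A$ as in Section~\ref{problem} there are constants $\beta$ and $C$ such that, for each $\delta\in(0,1)$ and all sufficiently large $\lambda$,
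\[
Q(\lambda-\delta)-C\big(\delta+\nu(\cP_\cF)\big)\le\frac{N(\lambda)-\alpha\lambda^d}{\lambda^{d-1}}-\beta\le Q(\lambda+\delta)+C\big(\delta+\nu(\cP_\cF)\big).
\]
\end{theorem}

The shifts by $\delta$ are needed already for scalar operators, because $Q$ may have jumps. Letting $\delta\to0$ gives the following answers to Questions 1 and 2.

\begin{theorem}\label{cor}
\begin{enumerate}[(a)]
\item For any elliptic system whose closed rays have measure zero, \eqref{two} holds. Equivalently, $\lambda_k=(k/\alpha)^{1/d}-\beta/(d\alpha)+o(1)$.
\item Suppose that $\nu(\cP_\cF)=0$, as is the case for every real-analytic principal symbol. Then \eqref{two} holds if and only if $Q(\lambda)\to0$ as $\lambda\to+\infty$. If $Q$ is uniformly continuous, then
\[
N(\lambda)=\alpha\lambda^d+(\beta+Q(\lambda))\lambda^{d-1}+o(\lambda^{d-1}).
\]
\end{enumerate}
\end{theorem}

The hypothesis of (a) is implied by those of \cite{I1,R,KR}. It needs neither diagonalizability nor any condition on Poisson brackets, and it ignores trajectories that break at crossings of finite order.

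\begin{theorem}\label{beta}
Let $g(\mu):=\mu^{1-d}$ for $\mu>0$ and $g(\mu):=0$ for $\mu<0$. Let $\mu_j$ be the distinct eigenvalues of $a$ at a given point and $\Pi_j$ their eigenprojections. Then
\[
\beta=\frac1{(d-1)(2\pi)^d}\int_{S^*M}\Big(\tr\big(g'(a)a_0\big)+\frac i2\sum_{j,l}g[\mu_j,\mu_j,\mu_l]\,\tr\big(\Pi_j\{a,\Pi_l,a\}\big)\Big)dS,
\]
where $g[\cdot,\cdot,\cdot]$ is the second divided difference.
\end{theorem}

No eigenvalue or eigenprojection is differentiated here, and the integrand is bounded. For simple eigenvalues, expanding the divided difference recovers the integral over $M$ of the formula in \cite{CDV}.

When $\nu(\cP_\cF)>0$ we bound the contribution of $\cP_\cF$ but do not compute it. This contribution is really present, and the principal symbol does not determine it.

\begin{theorem}\label{sharp}
On $\mathbb T^2$ there are two $2\times2$ systems with the same principal symbol $\operatorname{diag}(\mu_1,\mu_2)$, where $\mu_1,\mu_2$ are smooth and positive, with the following properties. The periodic points of both Hamiltonian flows have measure zero, and $Q=0$. One system satisfies \eqref{two}. The other has each positive integer $k$ as an eigenvalue of multiplicity at least $2k+1$.
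\end{theorem}

\begin{remark}
A system of order $s>0$ is covered by passing to the classical first order operator $\operatorname{sgn}(A)|A|^{1/s}$. This multiplies each $D_k$ by a factor bounded above and below on $S^*M$, so it does not change $\cF$. The proofs apply equally to Hermitian vector bundles.
\end{remark}

Section~\ref{geometry} diagonalizes the symbol at the crossing set and proves Proposition~\ref{rays}. Section~\ref{open} deals with the points that lie on no closed ray. Section~\ref{closed} computes the contribution of $\cP$ and completes the proofs of Theorems~\ref{main} and~\ref{beta}. Section~\ref{example} contains the example. The appendix states the two substantial results that we quote. Standard semiclassical calculus \cite{DS,Zw} is used freely.

\section{Construction of the rays}\label{geometry}

In this section subsets of $S^*M$ are identified with cones. Eigenvalues are extended from $S^*M$ with homogeneity one, and coordinates and projections with homogeneity zero.

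\subsection{Diagonalization at the crossing set}

\begin{lemma}\label{formal}
Let $F(\tau,\omega)$, $(\tau,\omega)\in\R\times\R^{2d-2}$, be a smooth Hermitian matrix function defined near a set $K_0\subset\{\tau=0\}$ of positive $(2d-2)$-dimensional measure. There is a compact set $K\subset K_0$ of positive measure with the following property. Near $K$ there exist smooth real functions $\tilde\mu_1,\dots,\tilde\mu_l$ and smooth, nonzero, mutually orthogonal projections $\tilde\Pi_1,\dots,\tilde\Pi_l$ with sum $I$, such that
\begin{enumerate}[(i)]
\item $F-\sum_j\tilde\mu_j\tilde\Pi_j$ is flat on $K$;
\item for $i\ne j$, $\tilde\mu_i-\tilde\mu_j$ is a nonnegative integer power of $\tau$ times a nowhere vanishing smooth function.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the size of $F$, and we may pass to a subset of positive measure finitely many times. Let $F^\circ$ be the trace-free part of $F$. If $F^\circ$ is flat on a subset of positive measure, take $l=1$. Otherwise we may assume that $F^\circ$ vanishes to the same finite order $r\ge0$ at all points of $K_0$. Write
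\[
F^\circ=\sum_{i<r}\tau^iF_i(\omega)+\tau^rF'(\tau,\omega).
\]
The $F_i$ vanish on $K_0$, so they are flat at its density points. Keep only these points. Then $F^\circ-\tau^rF'$ is flat on $K_0$, and therefore $F'\neq0$ on $K_0$.

Being trace-free and nonzero, $F'$ has at least two distinct eigenvalues. Near a density point of $K_0$, Riesz projections split $F'$ into smooth Hermitian blocks of smaller size with disjoint spectra. Apply the induction hypothesis to the blocks in turn. This gives the conclusion for $F'$, because functions $\tilde\mu_j$ from different blocks differ on $K$. Multiply these functions by $\tau^r$ and add the scalar part of $F$.
\end{proof}

\begin{lemma}\label{diag}
Up to a set of $(2d-2)$-dimensional Hausdorff measure zero, $Z\setminus\cF\subset S^*M$ is a countable disjoint union of compact sets $K_n$ with the following properties. Near $K=K_n$ there are coordinates $(\tau,\omega)$ with $K\subset\{\tau=0\}$, smooth real functions $\mu_j$, and smooth mutually orthogonal projections $\Pi_j$ with sum $I$, such that
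\begin{enumerate}[(a)]
\item the $\mu_j$ satisfy condition (ii) of Lemma~\ref{formal};
\item in a neighbourhood of $K$, the open set $\cG:=\{\dist(\omega,K)<|\tau|^{1/2}\}$ does not meet $Z$, and $a=\sum_j\mu_j\Pi_j$ on $\cG$;
\item each $\mu_j$ has constant sign, and $H_{\mu_j}\tau$ vanishes either everywhere or nowhere on $K$.
\end{enumerate}
In particular $\nu(\Sigma\cap Z\setminus\cF)=0$, and $(a-\mu_j)\Pi_j$ is flat on $K\cup\cG$.
\end{lemma}

\begin{proof}
At a point of $Z\setminus\cF$, some derivative of $D_k$, $k=k(z)$, vanishes and has nonzero differential. So $Z\setminus\cF$ is covered by countably many smooth hypersurfaces. By exhaustion, it suffices to find a suitable $K$ inside any subset of $Z\setminus\cF$ that has positive measure in one such hypersurface $\{\tau=0\}$. We work in a neighbourhood where $k(z)=k$ is constant.

Apply Lemma~\ref{formal} to $a$, and put $\tilde a:=\sum_{j\le l}\tilde\mu_j\tilde\Pi_j$. The gaps between the $\tilde\mu_j$ are at least $c|\tau|^{r}$ for some $r$. Using the regularised distance to $K$ \cite[Ch.~VI]{St}, choose a smooth function $\chi$ on $\{\tau\ne0\}$ that equals $1$ on $\cG$, is supported in $\{\dist(\omega,K)\le C|\tau|^{1/2}\}$, and has derivatives growing at most like powers of $1/|\tau|$. On its support the distance to $K$ is $O(|\tau|^{1/2})$. Hence $\chi\cdot(a-\tilde a)$ extends to a smooth function that is flat on the whole hypersurface $\{\tau=0\}$.

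Put $\hat a:=\tilde a+\chi\cdot(a-\tilde a)$. For small $\tau\ne0$, let $\Pi_j$ be the Riesz projection of $\hat a$ for the circle of radius $c|\tau|^r/2$ about $\tilde\mu_j$, and let $\mu_j:=\tr(\hat a\Pi_j)/\tr\Pi_j$. By the resolvent identity, $\Pi_j-\tilde\Pi_j$ and $\mu_j-\tilde\mu_j$ are $O(|\tau|^\infty)$ with all derivatives. So $\Pi_j$ and $\mu_j$ extend smoothly across $\tau=0$, and (a) holds.

On $\cG$ we have $\hat a=a$, so $a$ has at least $l$ distinct eigenvalues there, and $l\le k$. If $l<k$, then $D_k$ computed for $\tilde a$ vanishes identically. Then $D_k$ computed for $a$ is flat on $K$, contrary to $K\cap\cF=\emptyset$. Thus $l=k$, and on $\cG$ each circle encloses exactly one distinct eigenvalue of $a$. This is (b). Properties (a) and (b) pass to compact subsets of $K$, so we can also arrange (c).
\end{proof}

\subsection{Characteristics near the crossing set}

Let $z_0\in\Sigma\cap K_n$ and $J:=\{j:\mu_j(z_0)=1\}$. Since $H_\tau\tau=0$, property (a) shows that $w:=H_{\mu_j}\tau(z_0)$ is the same for all $j\in J$. We call $z_0$ \emph{transversal} if $w\ne0$.

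Differentiating $a=\sum\mu_j\Pi_j$ at $z_0$ gives $\Pi(H_a\tau)\Pi=w\Pi$ there. By \eqref{velocity}, $H\tau(z)=\langle v,(H_a\tau)(z)v\rangle$ for any unit vector $v\in\operatorname{ran}\Pi(z)$. The distance from $v$ to $\operatorname{ran}\Pi(z_0)$ tends to zero as $z\to z_0$. Hence
\begin{equation}\label{normal}
H\tau(z)\to w\quad\text{as }z\to z_0\text{ in }\Sigma .
\end{equation}

\begin{lemma}\label{hit}
\begin{enumerate}[(a)]
\item Suppose that a characteristic passes through a transversal point at time $t_0$. On each side of $t_0$ it lies in $\cG$ for a short time, and is there an integral curve of a single $H_{\mu_j}$, $j\in J$. It is a ray near $t_0$ if and only if the two indices agree.
\item Let $\mathbb P$ be a finite measure on a family of characteristics defined on compact intervals of positive length. Suppose that
\begin{equation}\label{occupation}
\int|\{t:\gamma(t)\in O\}|\,d\mathbb P(\gamma)\le C\nu(O)\quad\text{for all Borel }O\subset\Sigma .
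\end{equation}
Then $\mathbb P$-almost every $\gamma$ meets $Z\setminus\cF$ only at transversal points.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{normal}, $|\tau|\ge c|t-t_0|$ along the curve, whereas $\dist(\omega,K_n)\le C|t-t_0|$. So the curve lies in $\cG$ for small $t-t_0\neq0$. There the $\mu_j$ are distinct, so the index $j$ with $\mu_j=1$ is constant on each side. The last assertion holds because the $\Pi_j(z_0)$ are distinct.

(b) We may restrict to curves whose duration is at least some $r_0>0$. The part of $Z\setminus\cF$ not covered by the $K_n$ can be covered by balls in $S^*M$ of radii $r_i<r_0$, with $\sum r_i^{2d-2}$ arbitrarily small. A curve that meets the $i$-th ball spends time at least $cr_i$ over the doubled ball. By \eqref{occupation}, such curves have measure at most $Cr_i^{2d-1}/r_i$. Summing over $i$ disposes of the uncovered part.

By Lemma~\ref{diag}(c), the non-transversal points of $\Sigma\cap K_n$ form a compact set. Given $\kappa>0$, \eqref{normal} gives $|H\tau|\le\kappa$ near this set. For small $r$, a curve that meets it therefore spends time at least $r$ in $\{|\tau|\le\kappa r\}$. This slab has $\nu$-measure $O(\kappa r)$, so these curves have measure $O(\kappa)$. Let $\kappa\to0$.
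\end{proof}

\begin{proof}[Proof of Proposition~\ref{rays}]
Start at $z\in\Sigma\setminus Z$. Follow $H$ outside $Z$, and pass through each transversal point without changing the index. Let $[0,t_*)$ be the maximal interval on which this is possible. By Lemma~\ref{hit}(a), the resulting curve is the only ray from $z$ on this interval, and its crossing times are locally finite. The same uniqueness holds backwards, so the time $t$ map is injective where it is defined and lands outside $Z$.

Given $t<t_*$, divide $[0,t]$ at finitely many rational times, none of them a crossing time, so that on each piece the ray is generated by one smooth Hamiltonian. This Hamiltonian is an eigenvalue outside $Z$, or one of the $\mu_j$. Composing the corresponding flows gives a smooth homogeneous canonical transformation $\Psi^t$ near $z$. There are countably many such itineraries. On the Borel set of points with a given itinerary, the time $t$ map equals $\Psi^t$. Hence the time $t$ map preserves $\nu$.

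It follows that the curves restricted to $[0,\min(t_*,t_1)]$ satisfy \eqref{occupation} with $\mathbb P=\nu$, for every $t_1$. If $t_*<\infty$, the endpoint lies in $Z$. It is not transversal, by Lemma~\ref{hit}(a) and maximality. By Lemma~\ref{hit}(b) it lies in $\cF$ for almost every $z$.

For the last statement we adapt the scalar argument, cf.\ \cite{SV}. Apply the implicit function theorem to a coordinate transversal to $H$. It shows that, up to a null set, $\cP$ is a countable union of Borel sets on each of which $T=\tilde T$ and $\Psi^{\tilde T(z)}(z)=z$, for one itinerary and one smooth function $\tilde T$ of homogeneity zero. At a density point of the cone over such a set we may differentiate this identity, obtaining
\[
d\Psi^{T}+H\otimes d\tilde T=\mathrm{Id}.
\]
The form $\xi\,dx$ is preserved by $\Psi^T$ and equals $1$ on $H$. Applying it gives $d\tilde T=0$, so $d\Psi^T=\mathrm{Id}$.
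\end{proof}

From now on we remove a null set from $\cP$, so that $\cP$ is Borel and all its points have the properties just proved. We enlarge $\cP_\cF$ to a Borel set of the same measure, disjoint from $\cP$, such that $\cP\cup\cP_\cF$ contains all closed rays.

\subsection{Tubes}

Suppose that $\mu_j>0$ and $H_{\mu_j}\tau\ne0$ on $K_n$. For $z$ near $K_n$, let $\omega_j(z)$ be the point at which the orbit of $H_{\mu_j}$ through $z$ meets $\{\tau=0\}$ in $S^*M$. Thus $H_{\mu_j}\omega_j=0$. Define the \emph{tube}
\[
\cT_{n,j}:=\{z:\ \mu_j(z)=1,\ \omega_j(z)\in K_n,\ |\tau(z)|\le\delta_n\}.
\]
For small $\delta_n$ it is a compact subset of $\Sigma\cap(K_n\cup\cG)$, so it meets no other $K_{n'}$. Choosing the $\delta_n$ successively, we make tubes with different $n$ disjoint. Tubes with the same $n$ intersect only in $\{\tau=0\}$.

We also record an identity. At a point where $(a-\mu)\Pi$ is flat, we have $\Pi\,d(a-\mu)=-d\Pi\,(a-\mu)$, and so
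\begin{equation}\label{herm}
\Pi\Big(a_0+\frac i2\{a-\mu,\Pi\}\Big)\Pi=\Pi\Big(a_0-\frac i2\{\Pi,a-\mu,\Pi\}\Big)\Pi .
\end{equation}
This matrix is Hermitian.

\section{The spectrum away from closed rays}\label{open}

\subsection{The local spectral measure}

Put $h:=1/\lambda$, and let $\Op$ be a semiclassical quantization on half-densities that agrees with the Weyl quantization in charts up to $O(h^2)$. By Theorem~\ref{ivrii}, $N(\lambda+1)-N(\lambda)=O(\lambda^{d-1})$. So every sequence $\lambda\to+\infty$ has a subsequence along which
\begin{equation}\label{m}
h^{d-1}\sum_kg(\lambda_k-\lambda)\langle v_k,\Op(p)v_k\rangle\longrightarrow\int p(z)g(E)\,d\fm(z,E)
\end{equation}
for all scalar $p\in C_c^\infty(T'M)$ and all $g\in C_c(\R)$. Here $\fm$ is a positive measure on $\Sigma\times\R$, by the sharp G{\aa}rding inequality and ellipticity off $\Sigma$. The counting bound extends \eqref{m} to Schwartz $g$. It also extends it to $g=O(E^{-2})$ if the sum is cut off to $\lambda_k\le2\lambda$. We fix such a subsequence and refine it when necessary.

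For Borel $S\subset\Sigma$ put $\fm_S:=\fm(S\times\cdot\,)$ and $n_S:=(2\pi)^{-d}\int_Sn\,d\nu$. Decrease $T_0$ so that Theorem~\ref{ivrii} applies. That theorem gives
\begin{equation}\label{mean}
\int\rho\,d\fm_S=n_S\int\rho\,dE\quad\text{if }\hat\rho\in C_c^\infty(-T_0,T_0),
\qquad \fm_S([E,E+1])\le C\nu(S).
\end{equation}
The second formula follows from the first by taking translates of a strictly positive $\rho$.

\begin{proposition}\label{flat}
If $S$ meets no closed ray, then $\fm_S=n_S\,dE$.
\end{proposition}

The proof occupies the rest of this section. Fix $\zeta$ with $\eta:=\operatorname{Im}\zeta>0$. Fix $\psi\in C_c^\infty(1/2,2)$ with $0\le\psi\le1$ and $\psi=1$ near $1$. Put
\[
R:=\psi(hA)(A-\lambda-\zeta)^{-1}.
\]
The counting bound gives $\|R\|_{\mathrm{HS}}^2=O(h^{1-d})$, and shows that the trace norm of $R$ is $O(h^{1-d}\log(1/h))$.

The Schwartz kernels of $h^{(d-1)/2}R$ are bounded in $L^2(M\times M)$, and are microlocalised in a compact subset of $T'M\times T'M$. So along a subsequence there is a positive semidefinite matrix measure $\bm\varpi$ such that
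\[
h^{d-1}\Tr\big(R^*\Op(b)R\,\Op(p)\big)\longrightarrow\int p(z)\tr\big(b(z')\,d\bm\varpi(z,z')\big)
\]
for scalar symbols $p$ and matrix symbols $b$. Put $\varpi:=\tr\bm\varpi$.

The operator $(hA-1)R=R(hA-1)$ has Hilbert--Schmidt norm $O(h^{1-d/2})=o(h^{(1-d)/2})$. Hence $\varpi$ is supported in $\Sigma\times\Sigma$, and
\begin{equation}\label{pol}
\bm\varpi=\Pi(z')\,\bm\varpi\,\Pi(z').
\end{equation}
Both marginals of $\varpi$ equal $\int|E-\zeta|^{-2}d\fm(\cdot,E)$, so they are at most $C\nu$.

We need this last bound also at small scales. There is $\gamma>0$ with the following property. If $p_h$ are scalar symbols supported in a fixed compact set, with derivatives of each order $k$ bounded by $C_kh^{-\gamma k}$, then
\begin{equation}\label{small}
\limsup h^{d-1}\|\Op(p_h)R\|_{\mathrm{HS}}^2\le C\limsup\int_\Sigma|p_h|^2d\nu .
\end{equation}
Indeed, bound $|E-\zeta|^{-2}$ by a sum of translates of a positive $\rho$ with summable coefficients. The far translates are controlled by the counting bound. To the others apply \eqref{uniform} with the symbol $|p_h|^2$. The error is $O(h^{1-\gamma L})=o(1)$ for small $\gamma$.

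\subsection{The transport equation}

In the next lemma $H$ acts in the variable $z'$.

\begin{lemma}\label{eq}
The identity
\begin{equation}\label{stationary}
\int Hg\,d\varpi=2\eta\int\big(g(z,z')-g(z',z')\big)\,d\varpi(z,z')
\end{equation}
holds in each of the following cases:
\begin{enumerate}[(a)]
\item $g$ is smooth;
\item $g=f(z,z')\mathbf 1_{\cT}(z')$ and $Hg:=(Hf)\mathbf 1_\cT$, where $\cT=\cT_{n,j}$ is a tube, and $f$ is smooth with $z'$-support compactly contained in the part of the domain of $\omega_j$ where $|\tau|<\delta_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By density in $C^1$ we may assume that the smooth function is a product $p(z)s(z')$ of real symbols. Put $P:=\Op(p)$, and write $\psi$ for $\psi(hA)$. Since $(A-\lambda-\zeta)R=\psi$, for a compactly microlocalised operator $B$ we have
\[
R^*\,i[A,B]\,R=2\eta R^*BR+i(\psi BR-R^*B\psi).
\]
For the operators $B$ used below, $P\psi B$ and $B\psi P$ both equal $BP\psi+O(h^{1/2})$. Multiply by $P$ and take the trace. Using the trace norm bound and $\psi(R-R^*)=2i\eta RR^*$, we obtain
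\begin{equation}\label{traceid}
\Tr(R^*i[A,B]RP)=2\eta\Tr(R^*BRP)-2\eta\Tr(R^*BPR)+o(h^{1-d}).
\end{equation}

(a) Take $B=\Op(s)$. Then $i[A,B]=\Op(H_as)+O(h)$. The second marginal of $\varpi$ is absolutely continuous, so \eqref{velocity} and \eqref{pol} give $\tr(H_as\,d\bm\varpi)=Hs\,d\varpi$. The limit of \eqref{traceid} is \eqref{stationary}.

(b) For $r>0$ choose a smooth function $0\le\theta_r\le1$ of $\omega_j$ that equals $1$ on $K_n$, is supported within distance $r$ of $K_n$, and has $k$-th derivatives $O(r^{-k})$. Take $r=h^\gamma$ with $\gamma>0$ small, and
\[
B:=\Op(\Pi_j)\Op(\theta_rs)\Op(\Pi_j),
\]
with $\Pi_j$ and $\mu_j$ cut off outside a neighbourhood of $\operatorname{supp}s$. Microlocally near $\operatorname{supp}s$, the composition formula gives
\begin{gather*}
A\Op(\Pi_j)=h^{-1}\Op(\Pi_j)\Op(\mu_j)+h^{-1}\Op\big((a-\mu_j)\Pi_j\big)+\Op(b_0)+O(h),\\
b_0:=a_0\Pi_j+\tfrac i2\{a-\mu_j,\Pi_j\}+i\{\mu_j,\Pi_j\}.
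\end{gather*}
The support of $\theta_rs$ lies within $O(r)$ of the cone over $\cT$, on which $(a-\mu_j)\Pi_j$ is flat. So the second term contributes $O(h^\infty)$ to $[A,B]$. For the same reason, the leading symbol of $B$ commutes with $a$ up to $O(h^\infty)$, so \eqref{traceid} applies. Since $H_{\mu_j}\theta_r=0$, we find, in operator norm,
\[
i[A,B]=\Op\big(\theta_r\,[(H_{\mu_j}s)\Pi_j+s\,b_1]\big)+o(1),\qquad b_1:=i(b_0\Pi_j-\Pi_jb_0^*).
\]

In each trace in \eqref{traceid} we may replace $\theta_{h^\gamma}$ by $\theta_{r_0}$ with $r_0$ fixed. By \eqref{small} and the Cauchy--Schwarz inequality, the error in the limit tends to zero with $r_0$. Letting $h\to0$ and then $r_0\to0$ therefore replaces $\theta_r$ by the indicator function of $\{\omega_j\in K_n\}$.

Almost every $z'\in\Sigma\cap\operatorname{supp}s$ with $\omega_j(z')\in K_n$ lies in $\cG$. There $\Pi(z')=\Pi_l(z')$ for exactly one $l$, and $l=j$ precisely on $\cT$. We have $\Pi_lb_1\Pi_l=0$ for every $l$. For $l\ne j$ this is immediate. For $l=j$ it follows from \eqref{herm} and $\Pi_j\,d\Pi_j\,\Pi_j=0$. By \eqref{pol}, the term with $b_1$ drops out, and $\tr(\Pi_j\,d\bm\varpi)=\mathbf 1_\cT\,d\varpi$ on this set. The limit of \eqref{traceid} is again \eqref{stationary}.
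\end{proof}

\subsection{Decomposition into rays}

\begin{lemma}\label{joined}
For $\varpi$-almost every $(z,z')$ we have $z\ne z'$, and there is a ray from $z$ to $z'$.
\end{lemma}

\begin{proof}
In local coordinates, apply Lemma~\ref{eq}(a) to $g=r\,p(z)f((z'-z)/r)$ with $f\in C_c^\infty$, and let $r\to0$. The right-hand side tends to zero. The left-hand side tends to the integral of $p\,df(0)(H)$ over the diagonal. Since $H\ne0$, the diagonal has $\varpi$-measure zero.

To prevent a change of index at transversal points, we add a coordinate that records the index. Choose $\vartheta_n\in C_c^\infty(-\delta_n,\delta_n)$ with $\vartheta_n(0)>0$, and put
\[
\Theta:=\sum_{n,j}j\,\vartheta_n(\tau)\,\mathbf 1_{\cT_{n,j}} .
\]
Take the $\vartheta_n$ so small that $\Theta$ and its derivative $H\Theta$ along the tubes are bounded. The tubes are disjoint up to null sets. So for smooth $f$ we have, almost everywhere,
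\[
f(z,z',\Theta(z'))=f(z,z',0)+\sum_{n,j}\mathbf 1_{\cT_{n,j}}(z')\big[f(z,z',j\vartheta_n(\tau))-f(z,z',0)\big].
\]
After multiplication by a cut-off equal to $1$ near the tube, each term of the sum is covered by Lemma~\ref{eq}(b). By dominated convergence, \eqref{stationary} holds for $g=f(z,z',\Theta(z'))$.

Let $\tilde\varpi$ and $\tilde\sigma$ be the images of $\varpi$ under the maps sending $(z,z')$ to $(z,z',\Theta(z'))$ and to $(z',z',\Theta(z'))$, respectively. Embed $T'M\times T'M\times\R$ in a Euclidean space, and put $X:=(0,H,H\Theta)$. We have shown that
\[
\operatorname{div}(X\tilde\varpi)=2\eta(\tilde\sigma-\tilde\varpi).
\]
The measures $\tilde\sigma$ and $\tilde\varpi$ are mutually singular, and $|X|$ lies between two positive constants.

Theorem~\ref{smirnov} now gives a finite measure $\mathbb P$ on curves, which we parametrise as integral curves of $X$. Their initial points are distributed as $2\eta\tilde\sigma$, their final points as $2\eta\tilde\varpi$, and their occupation measure is at most $\tilde\varpi$. Along almost every curve the component $z$ is constant, and $z'(t)$ is a characteristic starting at $z$. The third component is continuous and equals $\Theta(z'(t))$ for almost all $t$.

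These characteristics satisfy \eqref{occupation}. By Lemma~\ref{hit}(b), almost all of them meet $Z\setminus\cF$ only at transversal points. At such a point of $K_n$, let $j$ and $j'$ be the indices before and after the crossing. The curve runs in $\cT_{n,j}$ and then in $\cT_{n,j'}$. Continuity of the third component gives $j\vartheta_n(0)=j'\vartheta_n(0)$, so $j=j'$. Thus almost every $z'(t)$ is a ray.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{flat}]
Choose a Borel set $Y$ of full $\varpi$-measure consisting of pairs as in Lemma~\ref{joined}, with neither point in the null set $Z\setminus\cF$. Let $Y^t$ and $\varpi^t$ be the images of $Y$ and $\varpi$ under the exchange of $z$ and $z'$. If $(z,z')\in Y\cap Y^t$, the two rays joining these points form a closed ray through $z$.

By cyclicity of the trace, the scalar semiclassical measure of $R^*$ is $\varpi^t$. Along a subsequence, define the joint measure $\varpi'$ of $R^*$ and $R$ by
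\[
h^{d-1}\Tr\big(R\Op(s)R\,\Op(p)\big)\longrightarrow\int p(z)s(z')\,d\varpi'(z,z').
\]
By the Cauchy--Schwarz inequality, $\varpi'$ is absolutely continuous with respect to both $\varpi$ and $\varpi^t$. So it is carried by $Y\cap Y^t$, and $\varpi'(S\times\Sigma)=0$. Taking $s=1$ near $\Sigma$ and comparing with \eqref{m}, we obtain
\[
\int(E-\zeta)^{-2}\,d\fm_S(E)=0 .
\]
This holds for every $\zeta$ in the upper half-plane. Hence the Poisson integral of $\fm_S$ is constant, and $\fm_S$ is a multiple of Lebesgue measure. The multiple is given by \eqref{mean}.
\end{proof}

\section{The contribution of closed rays}\label{closed}

\subsection{Wave packets}\label{packets}

Put $\ep:=h^{1/2}$. In a chart, for $z=(x,\xi)$ and a Schwartz profile $F(y)$, define
\[
W_zF(x'):=h^{-d/4}e^{i\xi\cdot(x'-x)/h}F\big((x'-x)/\ep\big),
\]
multiplied by a fixed cut-off. We use three standard facts, cf.\ \cite{CRR}.
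\begin{enumerate}[(i)]
\item $\Op(p)W_zF$ is computed, with an error $O(\ep^3)$ in $L^2$, by letting the Weyl quantization in $(y,D_y)$ of the second order Taylor polynomial of $p(z+\ep\,\cdot\,)$ act on $F$. We use the Weyl symbol in the chart.
\item Up to $O(\ep)$, a change of chart acts on profiles by a metaplectic operator. This operator quantizes the differential of the induced canonical map.
\item $|\langle W_zF,W_{z'}F'\rangle|\le C_k(1+\dist(z,z')/\ep)^{-k}$ for all $k$.
\end{enumerate}

Fix $z\in\cP$, with ray $z(t)$ and minimal period $T$. Divide $[0,T]$, at times that are not crossing times, into finitely many intervals. On each of them we use one chart and one smooth pair $(\mu,\Pi)$ from Section~\ref{geometry}, so that $b:=a-\mu$ has $b\Pi$ flat along the ray. We use the same chart at $t=0$ and $t=T$. Since $\dot z\ne0$, fact (iii) and Schur's test give
\begin{equation}\label{schur}
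\Big\|\int_0^Tf(t)W_{z(t)}F(t)\,dt\Big\|^2\le C\ep\int_0^T|f|^2dt
\end{equation}
for families $F(t)$ bounded in the Schwartz space.

Let $B_t$ be the Weyl quantization in $(y,D_y)$ of the quadratic part of the Taylor expansion of $\mu$ at $z(t)$. For a scalar profile $G$, solve $(D_t+B_t)G(t)=0$ with $G(0)=G$, applying (ii) at changes of chart. The map $G\mapsto G(T)$ is a metaplectic operator quantizing the linearised return map, which is the identity. So it is multiplication by a number of modulus one. This number is the Maslov factor $c(z)$.

Put $L:=\mu_x(z)\cdot y+\mu_\xi(z)\cdot D_y$ and
\[
\kappa(G):=\int_\R\langle G,e^{-i\sigma L}G\rangle\,d\sigma\ge0 .
\]

\begin{lemma}\label{beam}
Let $v$ be a unit vector with $\cM(z)v=e^{iq}v$, and put $\varrho:=e^{i(\lambda+\zeta)T+iq}$. Then
\[
\eta\,\big\|(A-\lambda-\zeta)^{-1}W_z[Gv]\big\|^2=\ep\,\kappa(G)\,\frac{1-|\varrho|^2}{2|1-\varrho|^2}+o(\ep).
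\]
\end{lemma}

\begin{proof}
Let $v(t)$ solve \eqref{transport} with $v(0)=v$, and put $\phi(t):=W_{z(t)}[G(t)v(t)]$. Then $\phi(T)=e^{iq}\phi(0)$. By \eqref{transport} and \eqref{herm}, the vector
\[
r(t):=D_tv+a_0v+\tfrac i2\{b,\Pi\}v
\]
satisfies $\Pi r=0$. Away from the crossing times, $b(z(t))$ is invertible on $\ker\Pi$. Choose a smooth function $0\le\chi_\delta\le1$ that vanishes near the crossing times and equals $1$ outside a set of measure $\delta$.

Let $F(t)$ be the result of applying the Taylor polynomial of $\Pi$, as in (i), to $G(t)v(t)$. Put
\[
\phi_\delta(t):=W_{z(t)}\big[F(t)-h\chi_\delta\,G(t)\,b(z(t))^{-1}r(t)\big]=\phi(t)+O_\delta(\ep).
\]
Hamilton's equations, together with $\xi\cdot\dot x=\mu=1$, give
\[
(hD_t+\Op(\mu))W_{z(t)}F(t)=hW_{z(t)}[(D_t+B_t)F(t)]+O(\ep^3).
\]
Moreover,
\[
\Op(b)\Op(\Pi)=\Op(b\Pi)+\tfrac{ih}2\Op(\{b,\Pi\})+O(h^2),
\]
and $\Op(b\Pi)\phi(t)=O(\ep^3)$ by flatness. Since $hA=\Op(\mu+b+ha_0)+O(h^2)$ microlocally, we obtain
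\begin{equation}\label{approx}
(D_t+A)\phi_\delta=(1-\chi_\delta)W_{z(t)}[G(t)r(t)]+O_\delta(\ep).
\end{equation}
At the division times $\phi_\delta$ has jumps of size $O_\delta(\ep)$. We draw two conclusions, in each case letting first $h\to0$ and then $\delta\to0$.

First, Duhamel's formula gives, uniformly on $[0,T]$,
\begin{equation}\label{duhamel}
e^{-itA}\phi(0)=\phi(t)+o(1).
\end{equation}
Second, put $u:=\int_0^Te^{i(\lambda+\zeta)t}\phi(t)\,dt$. Multiply \eqref{approx} by $e^{i(\lambda+\zeta)t}$, integrate by parts in $t$, and apply $(A-\lambda-\zeta)^{-1}$, whose norm is at most $1/\eta$. By \eqref{schur}, the right-hand side of \eqref{approx} contributes $O(\delta^{1/2}\ep^{1/2})+O_\delta(\ep)$. Hence
\begin{equation}\label{res}
(1-\varrho)(A-\lambda-\zeta)^{-1}\phi(0)=iu+o(\ep^{1/2}).
\end{equation}

It remains to compute $\|u\|^2$. By \eqref{schur}, small neighbourhoods of the crossing times and of the endpoints may be removed from the integral. On the remaining set, $z(t)=z(t')$ only if $t=t'$, by uniqueness of the ray and minimality of $T$. Put $t'=t+\ep\sigma$. By (iii), dominated convergence applies in $(t,\sigma)$. For $\sigma\ge0$, \eqref{duhamel} and unitarity give
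\[
\langle e^{i\lambda t}\phi(t),e^{i\lambda t'}\phi(t')\rangle=\langle\phi(0),e^{i\lambda\ep\sigma}\phi(\ep\sigma)\rangle+o(1)\longrightarrow\langle G,e^{-i\sigma L}G\rangle .
\]
The last step holds because, by Taylor expansion and $\xi\cdot\dot x=1$, the packet $e^{i\lambda\ep\sigma}\phi(\ep\sigma)$ has at $z$ the limiting profile
\[
e^{i\sigma\dot\xi\cdot y-i\sigma^2\dot\xi\cdot\dot x/2}G(y-\sigma\dot x)\,v=(e^{-i\sigma L}G)\,v .
\]
Negative $\sigma$ is treated by symmetry. Therefore
\[
\|u\|^2=\ep\kappa(G)\int_0^Te^{-2\eta t}dt+o(\ep)=\ep\kappa(G)\frac{1-|\varrho|^2}{2\eta}+o(\ep).
\]
Substitute this into \eqref{res}.
\end{proof}

\subsection{Spectral analysis}

\begin{proposition}\label{periodic}
Along the chosen subsequence, the measures $n_\cP\,dE+d_EQ(\lambda+E)$ converge to $\fm_\cP$ when tested against Schwartz functions.
\end{proposition}

\begin{proof}
Define positive measures on $\Sigma\times\R$ by
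\[
\fm'_\lambda:=\frac1{(2\pi)^d}\int_\cP\delta_z\otimes\sum_l\sum_{k\in\mathbb Z}\frac{2\pi}T\,\delta_{(2\pi k-q_l)/T-\lambda}\;d\nu(z).
\]
Their projections to $\R$ are the measures in the statement. Since $T\ge T_0$, Poisson summation shows that they satisfy \eqref{mean} with $S$ replaced by $S\cap\cP$ on the right. Let $\fm'$ be any limit point. It is carried by $\cP\times\R$. Poisson summation also gives, with $\varrho_l:=e^{i(\lambda+\zeta)T+iq_l}$,
\begin{equation}\label{poisson}
\int p^2\operatorname{Im}\frac1{E-\zeta}\,d\fm'_\lambda=\frac{\pi}{(2\pi)^d}\int_\cP p^2\sum_l\frac{1-|\varrho_l|^2}{|1-\varrho_l|^2}\,d\nu .
\end{equation}

We claim that $\fm\ge\fm'$. Cover $M$, up to a null set, by finitely many disjoint open sets, each relatively compact in a chart. Fix $G_0\in C_c^\infty(\R^d)$ of norm one. Eigenprojections $\Pi(z)$ at different points of $\Sigma$ on the same half-line are orthogonal. So the coherent state resolution of the identity gives
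\[
\mathrm{Id}\ge\frac1{(2\pi h)^d}\int_\cP\int_0^\infty\sum_v\big|W_{(x,r\xi)}[G_0v]\big\rangle\big\langle W_{(x,r\xi)}[G_0v]\big|\;r^{d-1}dr\,d\nu(x,\xi).
\]
Here $v$ runs over an orthonormal eigenbasis of $\cM(x,\xi)$, and we omit those $x$ for which the packet is not supported in one of the open sets.

Put $r=1+\ep w$. Then $W_{(x,r\xi)}[G_0v]=W_z[G_wv]$ with $G_w:=e^{iw\xi\cdot y}G_0$. Conjugation by $e^{iw\xi\cdot y}$ turns $L$ into $L+w$, so Fourier inversion gives $\int\kappa(G_w)\,dw=2\pi$.

Let $p\in C_c^\infty(T'M)$ be real. For fixed $z$ and $w$,
\[
R\Op(p)W_z[G_wv]=p(z)(A-\lambda-\zeta)^{-1}W_z[G_wv]+O(\ep).
\]
Bound $\eta h^{d-1}\|R\Op(p)\|^2_{\mathrm{HS}}$ from below by the resolution of the identity, and apply Lemma~\ref{beam}. The resulting nonnegative integrand in $(z,w)$ differs from
\[
(2\pi)^{-d}p(z)^2\kappa(G_w)\sum_l\frac{1-|\varrho_l|^2}{2|1-\varrho_l|^2}
\]
by a quantity that tends to zero pointwise. This expression is dominated by the integrable function $C\kappa(G_w)$. Fatou's lemma, \eqref{m} and \eqref{poisson} yield
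\[
\int p^2\operatorname{Im}\frac1{E-\zeta}\,d\fm\ge\int p^2\operatorname{Im}\frac1{E-\zeta}\,d\fm' .
\]
This holds for all $p$ and $\zeta$. Letting $\operatorname{Im}\zeta\to0$ proves the claim.

By \eqref{mean}, the positive measure $\fm-\fm'$ has zero integral over $\cP\times\R$ against a strictly positive $\rho$. So $\fm=\fm'$ on $\cP\times\R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $N_f(\lambda):=\int N(\lambda+E)f(E)\,dE$. Take an even $\rho$ with $\hat\rho\in C_c^\infty(-T_0,T_0)$ and $\hat\rho=1$ near $0$. Take $\theta\in C_c^\infty(0,\delta)$ with $\theta\ge0$ and $\int\theta=1$. Then
\[
N_\theta(\lambda)-N_\rho(\lambda)=\sum_kg(\lambda_k-\lambda),\qquad g(E):=\int_E^\infty(\theta-\rho).
\]
The function $g$ is Schwartz, $|g(E)|\le C(1+E^2)^{-1}$ uniformly in $\delta$, and $\int g=O(\delta)$.

Split $\Sigma$ into $\cP$, $\cP_\cF$ and the rest. Apply Proposition~\ref{periodic}, the bound in \eqref{mean}, and Proposition~\ref{flat}, respectively. Every sequence $\lambda\to+\infty$ has a subsequence to which these apply. Hence, with constants independent of $\delta$,
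\[
\lambda^{1-d}\big(N_\theta(\lambda)-N_\rho(\lambda)\big)=\int(\theta-\rho)(E)\,Q(\lambda+E)\,dE+O\big(\delta+\nu(\cP_\cF)\big)+o(1).
\]
The term with $\rho$ in the integral vanishes, because the Fourier transform of $Q$ is supported in $\{|t|\ge T_0\}$. By Theorem~\ref{ivrii}(b), $N_\rho(\lambda)=\alpha\lambda^d+\beta\lambda^{d-1}+o(\lambda^{d-1})$. Finally,
\[
N_\theta(\lambda-\delta)\le N(\lambda)\le N_\theta(\lambda),
\]
and $Q(\lambda)+n_\cP\lambda$ is nondecreasing. Both inequalities of the theorem follow.
\end{proof}

\subsection{The second coefficient}

\begin{proof}[Proof of Theorem~\ref{beta}]
Let $f\in C_c^\infty(0,\infty)$ and $I_f:=\int f(r)r^{d-2}dr$. Convolution with $\rho$ changes $f(h\,\cdot)$ by $O(h^\infty)$. So Theorem~\ref{ivrii}(b) gives
\[
\Tr f(hA)=d\alpha\,h^{-d}\int f(r)r^{d-1}dr+(d-1)\beta\,I_f\,h^{1-d}+o(h^{1-d}).
\]
On the other hand, the Weyl symbol of $(\zeta-hA)^{-1}$ begins with $r_0+hr_1$, where
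\[
r_0=(\zeta-a)^{-1},\qquad r_1=r_0a_0r_0+\tfrac i2\,r_0\{a,r_0\}.
\]
Thus $\tr r_1=\tr(r_0^2a_0)+\frac i2\tr(r_0^2\{a,r_0,a\})$. By the Helffer--Sj\"ostrand formula, the coefficient of $h^{1-d}$ in $\Tr f(hA)$ is
\[
\frac1{(2\pi)^d}\int_{T^*M}\Big(\tr\big(f'(a)a_0\big)+\frac i2\sum_{j,l}f[\mu_j,\mu_j,\mu_l]\tr\big(\Pi_j\{a,\Pi_l,a\}\big)\Big)dx\,d\xi .
\]
Pass to polar coordinates. The symbol $a_0$ has homogeneity zero, and $\{a,\Pi_l,a\}$ has homogeneity one. So in both terms the radial integral replaces $f$ by the function $\mu\mapsto\int_0^\infty f(r\mu)r^{d-2}dr=I_f\,g(\mu)$. Comparing the two expansions proves the theorem.
\end{proof}

\section{An example: branching at a flat contact}\label{example}

We prove Theorem~\ref{sharp}. Let $M=(\R/2\pi\mathbb Z)^2$ and $\Gamma:=\{|\xi_2|<\xi_1\}$. Choose a smooth positive function $\mu_0(\xi)$ of homogeneity one that equals $\xi_1$ on $\Gamma$, and whose level curves have nonzero curvature outside $\overline\Gamma$. Put
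\[
s(\xi):=\xi_1\exp\big(-(1-\xi_2^2/\xi_1^2)^{-1}\big)\ \text{ on }\Gamma,\qquad s:=0\ \text{ elsewhere}.
\]
Let $\chi_1(x_1)$ and $\chi_2(x_1)$ be small smooth functions, each positive on an open arc and zero elsewhere, with disjoint supports. Define
\[
\mu_j:=\mu_0+\chi_js,\qquad A_0:=\mu_0(D),\qquad S_j:=\tfrac12\big(\chi_js(D)+s(D)\chi_j\big).
\]

The periodic points of the flow of $\mu_j$ form a null set. Outside $\overline\Gamma$ the flow is linear, with an irrational direction for almost every $\xi$. Inside $\Gamma$ the variable $\xi_2$ is conserved, and the level set $\{\mu_j=1\}$ is a graph $\xi_1=k(x_1,\xi_2)$ with $|\xi_2|<1$ and $k$ analytic in $\xi_2$. During one revolution in $x_1$, the variable $x_2$ changes by $-I'(\xi_2)$, where $I:=\int_0^{2\pi}k\,dx_1$. We have $I<2\pi$, and $I\to2\pi$ as $\xi_2\to\pm1$. So the analytic function $I'$ is not constant, and it lies in $2\pi\mathbb Q$ for only countably many $\xi_2$.

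Consider the symbol $a=\operatorname{diag}(\mu_1,\mu_2)$. Here $D_2=(\chi_1^2+\chi_2^2)s^2$ is flat at each of its zeros, so $Z=\cF$. A ray that avoids $\cF$ is therefore a trajectory of $\mu_1$ or of $\mu_2$. Hence $\nu(\cP)=0$ and $Q=0$.

The operator $\operatorname{diag}(A_0+S_1,A_0+S_2)$ has principal symbol $a$, and satisfies \eqref{two} by the scalar theorem \cite{DG}. Now let $U(x_1)$ be the rotation of $\mathbb C^2$ by a smooth angle that equals $0$ on $\operatorname{supp}\chi_1$ and $\pi/2$ on $\operatorname{supp}\chi_2$. The operator
\[
U^*\operatorname{diag}(A_0+S_1+S_2,\ A_0)\,U
\]
also has principal symbol $a$. Its spectrum contains that of $A_0$, in which each positive integer $k$ has multiplicity at least $2k+1$. This proves Theorem~\ref{sharp}. In particular, the term $\nu(\cP_\cF)$ cannot be omitted from Theorem~\ref{main}.

\appendix

\section{Quoted results}

The first result requires no assumption on multiplicities. See \cite{I1}, \cite[Ch.~4]{I2}, and the summary in \cite[Proposition~2.1.5, Theorem~2.1.6 and Remark~2.1.7]{I3}. The microhyperbolicity condition of these references follows from ellipticity and homogeneity.

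\begin{theorem}[Ivrii]\label{ivrii}
Let $A$ be as in Section~\ref{problem}. There are $T_0>0$ and $\beta\in\R$ such that the following hold for $\hat\rho\in C_c^\infty(-T_0,T_0)$, as $h=1/\lambda\to0$.
\begin{enumerate}[(a)]
\item For scalar $p\in C_c^\infty(T'M)$,
\[
h^{d-1}\sum_k\rho(\lambda_k-\lambda)\langle v_k,\Op(p)v_k\rangle=\frac1{(2\pi)^d}\int\rho\,dE\int_\Sigma p\,n\,d\nu+O(h).
\]
\item If $\hat\rho=1$ near $0$, then $\int N(\lambda+E)\rho(E)\,dE=\alpha\lambda^d+\beta\lambda^{d-1}+o(\lambda^{d-1})$.
\end{enumerate}
\end{theorem}

The remainder in (a) is a continuous bilinear form in $(\hat\rho,p)$. For supports in fixed compact sets, the uniform boundedness principle therefore gives $C$ and $L$ such that it is at most
\begin{equation}\label{uniform}
Ch\,\|\hat\rho\|_{C^L}\|p\|_{C^L}.
\end{equation}

\begin{theorem}[Smirnov {\cite[Theorem~C]{Sm}}]\label{smirnov}
Let $\mathbf T$ be a finite vector measure on $\R^N$ whose divergence is a finite measure. There is a finite measure $\mathbb P$ on simple oriented curves of finite length with the following properties. The initial points are distributed as $(\operatorname{div}\mathbf T)^+$ and the final points as $(\operatorname{div}\mathbf T)^-$. The integral with respect to $\mathbb P$ of the arc length measures is at most $|\mathbf T|$. Almost every curve has unit tangent $d\mathbf T/d|\mathbf T|$ at almost all of its points.
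\end{theorem}

\end{document}
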